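\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}

\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}\def\cP{{\mathcal P}}\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}\def\cW{{\mathcal W}}\def\cZ{{\mathcal Z}}
\def\sA{{\mathsf A}}\def\fS{{\mathfrak S}}\def\fm{{\mathfrak m}}
\def\bA{{\mathbb A}}\def\bC{{\mathbb C}}\def\bF{{\mathbb F}}
\def\bG{{\mathbb G}}\def\bL{{\mathbb L}}\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}\def\bR{{\mathbb R}}\def\bZ{{\mathbb Z}}
\def\rH{{\mathrm H}}\def\MU{\mathrm{MU}}
\def\ch{\mathrm{ch}}\def\td{\mathrm{td}}\def\vir{\mathrm{vir}}

\begin{document}
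\title[Singular cubic hypersurfaces]{Irrationality of singular cubic hypersurfaces over nonclosed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a cubic hypersurface of odd dimension at least three, with linearly independent singularities of type $\sA$, is irrational unless it has a singular point of odd degree. Over the reals, this is a criterion for rationality.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

This note concerns cubic hypersurfaces
$$
X\subset\bP^{n+1},\qquad n\ge3,
$$
over a field $k$ of characteristic zero, whose singular points are not defined over $k$. The lines through a double point parametrize $X$ over $\bar k$. We ask whether $X$ can be rational over $k$.

Smooth complex cubic threefolds are irrational \cite{CG}, and so are very general cubic fourfolds \cite{KKPY}. Very general hypersurfaces of degree at least four are stably irrational in every dimension \cite{Hot}, \cite{BBPZ}. For geometrically rational varieties, much of the progress concerns threefolds \cite{BW}, \cite{HT}, \cite{CTP}, \cite{BP}. Our starting point is the work of Cheltsov, Tschinkel and Zhang \cite{CTZ} on real singular cubic threefolds. They use three obstructions:
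\begin{itemize}
\item disconnectedness of the real locus,
\item Galois cohomology of the Picard group,
\item intermediate Jacobians and their torsors.
\end{itemize}
With these they show that a cubic threefold with two conjugate nodes is irrational. Four nonreal nodes in general position, with connected real locus, is one of the cases they leave open. In higher dimensions the first two obstructions often vanish, and the third is not available.

Let $\Sigma\subset X$ be the {\em singular scheme}, cut out by the partial derivatives. We call a finite subscheme of $\bP^{n+1}$ {\em linearly independent} if it imposes independent conditions on linear forms. A variety is {\em ruled} over $k$ if it is $k$-birational to a product $V\times\bP^1$.

\begin{theo}
\label{theo:main}
Let $X$ be a cubic hypersurface of odd dimension $n\ge3$ over a field $k$ of characteristic zero. Assume that each singular point of $X_{\bar k}$ is of type $\sA_s$ for some $s$, and that $\Sigma$ is linearly independent. If $\Sigma$ has no closed point of odd degree, then $X$ is not ruled over $k$, and hence not rational over $k$.
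\end{theo}

For cubics with such singularities, the theorem has the following consequences:
\begin{itemize}
\item Over $\bR$, the cubic is rational if and only if it has a real singular point. For $n=3$, this settles the case of four nodes in general position.
\item Over any $k$, it becomes rational over some extension of odd degree if and only if it has a singular point of odd degree.
\item In every odd dimension $n\ge3$ there are $\bC$-rational, $\bR$-irrational cubics with real locus $\bP^n(\bR)$ (Example~\ref{exam:real}).
\item In every odd dimension $n\ge5$ there are cubics over $\bQ$ that are rational over all completions of $\bQ$ but not over $\bQ$ (Example~\ref{exam:hasse}).
\end{itemize}
The scheme $\Sigma$ may be empty, so smooth cubics of odd dimension are covered too. Proposition~\ref{prop:general} weakens the assumption of linear independence, and Proposition~\ref{prop:even} treats even dimensions. We do not treat other singularity types. The method does not obstruct stable rationality: there are stably rational smooth cubics in all dimensions $\ge3$ \cite{TZ}.

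The obstruction comes from the topology of a {\em different} variety. Let $X$ over $k\subset\bC$ and $Y$ over $\bR$ be smooth, projective and geometrically connected, with ample line bundles $\cO(1)$ defined over these fields. We call $Y$ a {\em real deformation} of $X$ if $X_\bC$ and $Y_\bC$ are fibers of a smooth polarized family over a smooth connected complex variety. We fix a path in the base, and use it to identify the complex cobordism groups $\MU^*(X)$ and $\MU^*(Y)$ of the complex points. For a closed subset $D\subset X$, let
$$
\mathrm{Alg}(D)\subset\MU^*(X)
$$
be generated by the classes of morphisms $Z\to D$, where $Z$ is smooth and projective over the ground field. We use the same notation on $Y$.

\begin{theo}
\label{theo:oval}
Let $Y$ be a real deformation of $X$. Let $D\subset Y$ be a real closed subset that misses a connected component of $Y(\bR)$. Assume that for every closed $B\subsetneq X$, every element of $\mathrm{Alg}(B)$ has an odd multiple in $\mathrm{Alg}(D)$. Then $X$ is not ruled over $k$.
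\end{theo}

For geometrically rational Fano threefolds, Fanelli and Mangolte \cite{FM} proved a statement in the opposite direction: a real point, and the absence of deformations with disconnected real locus, imply rationality.

Here is the idea of the proof. A ruling has exactly one curve through a general point. Degeneration and localization express this number through counts of rational curves on $X$ joining a point to a divisor. One of these counts must be odd. We move it to $Y$, where it is even, because no such curve is real.

Ordinary Gromov--Witten invariants have denominators, so we count in Morava $E$-theory of large height. Using Morava theories to remove these denominators is due to Abouzaid and Blumberg \cite{AB} and to Abouzaid, McLean and Smith \cite{AMS}, building on \cite{Cheng}. Character, Riemann--Roch and localization formulas like those in Section~\ref{sect:counts} appear in \cite{Ganter} and \cite{Yan}; we prove the versions that we need, at the prime $2$. The use of degeneration to compare curve counts on birational varieties follows Hu, Li and Ruan \cite{HLR}. Keeping track of permutations of marked points is modeled on \cite{Giv}.

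\section{Virtual counts}
\label{sect:counts}

From now on, ground fields are subfields of $\bC$. A {\em stack} will mean a quasi-smooth closed derived substack of a smooth proper Deligne--Mumford stack that is a global quotient and has projective coarse space. Spaces of genus zero stable maps to smooth projective varieties are examples \cite{STV}. Fiber products are derived. The cohomology of a stack is that of the Borel construction of its complex points. Let $\bL=\MU^*(\mathrm{pt})$; this ring is generated by varieties defined over $\bQ$.

\subsection*{Morava theory}
Fix $h\ge1$. Let $E$ be Morava $E$-theory of height $h$ at the prime $2$. The ring $R=E^0(\mathrm{pt})$ is a complete regular local ring of characteristic zero, with maximal ideal $\fm$ and finite residue field. By periodicity, we place all even classes in degree $0$. Choose a complex orientation whose formal group law $F$ reduces to the Honda law. We use two facts.

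\begin{itemize}
\item[{\bf (E1)}] Modulo $\fm$, we have $[2](z)=z^{2^h}$, and $F$ is additive in degrees below $2^h$. Thus $\bL\to R/\fm$ kills $2$ and all classes of dimension strictly between $0$ and $2^h-1$.
\item[{\bf (E2)}] For a stack $\cM$, the ring $E^0(\cM)$ is finite over $R$. A class whose restrictions to points lie in $\fm$ is nilpotent modulo $\fm$.
\end{itemize}
Finiteness follows from the case of classifying spaces of finite groups \cite{HKR}, by induction on equivariant cells. It shows that $E^0(\cM)$ is a product of local rings. This ring is also the limit of the rings $E^0$ of finite subcomplexes, so it has no nontrivial idempotents if $\cM_\bC$ is connected. This gives the second part of {\bf (E2)}.

Put $\Lambda=(\bZ/2^a)^h$ with $a$ large. The inertia stack $I\cM=\mathrm{Map}(B\Lambda,\cM_\bC)$ is quasi-smooth, and its tangent complex is the $\Lambda$-invariant part of $T_\cM$. Let $K$ be an algebraic closure of the fraction field of $R$. Choose an isomorphism $\chi\mapsto t_\chi$ from the character group of $\Lambda$ to the $2^a$-torsion of $F$ in $K$. As in \cite{HKR}, it defines a homomorphism from the finite free $R$-algebra $E^0(B\Lambda)$ to $K$. Pull back along $B\Lambda\times I\cM\to\cM$, and apply this homomorphism and the Chern--Dold character. This gives a ring homomorphism
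$$
\ch\colon E^0(\cM)\to\rH^{2*}(I\cM,K).
$$
If $\Lambda$ acts on a line bundle $L$ through $\chi$, and $x$ is the ordinary first Chern class of $L$, then $\ch(c_1(L))=t_\chi+_F\exp_F(x)$. Define a multiplicative class by
$$
\td(L)=\begin{cases}x/\exp_F(x),&\chi=1,\\ (t_\chi+_F\exp_F(x))^{-1},&\chi\ne1,\end{cases}
$$
and set
\begin{equation}
\label{eqn:int}
\int_\cM\theta:=\deg\big(\ch(\theta)\,\td(T_\cM)\cap[I\cM]^{\vir}\big)\in K,\qquad\theta\in E^0(\cM).
\end{equation}
This is $R$-linear. It is deformation invariant, since rational virtual classes are. For a smooth projective variety it is the usual push-forward in $E$-theory.

\subsection*{Push-forward}
Let $f\colon\cZ\to\cB$ be a representable morphism of stacks, with $\cB$ smooth. Factor it as a closed embedding $\cZ\subset\cA$, with ideal $J$ and virtual normal bundle $N$, followed by a smooth projective morphism $\cA\to\cB$. Choose a vector bundle $V$ on $\cA$ and a surjection
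$$
V^\vee\to J\times_{J/J^2}N^\vee.
$$
We obtain a section $s$ of $V$ that cuts out the classical stack underlying $\cZ$, and an embedding $N\subset V|_\cZ$ whose image contains the normal cone.

Extend $N$ to a topological summand of $V$ near $\cZ$, and let $\bar s$ be the component of $s$ in $N$. The limits of the lines $\bC s$ lie in the normal cone, so $|\bar s|\ge c|s|$ near $\cZ$, for some $c>0$. Hence $\bar s$ pulls the Thom class of $N$ back to a class supported on $\cZ$. In rational cohomology this class is $[\cZ]^{\vir}$, because the graphs of the multiples of $s$ specialize to the normal cone \cite[Remark 5.1.1]{Ful}. Multiplying by it and pushing forward to $\cB$ defines $f_*$, in $\MU^*$ and in $E^*$. For smooth $\cZ$ this is the usual Gysin map.

\begin{lemm}
\label{lemm:rr}
\
\begin{enumerate}
\item If $q\colon\cM'\to\cM$ is smooth and projective, then $\int_{\cM'}\theta=\int_\cM q_*\theta$.
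\item For $f$ as above and any morphism $g\colon\cM\to\cB$,
$$
\int_{\cM\times_\cB\cZ}\theta\cdot\eta=\int_\cM\theta\cdot g^*f_*\eta,\qquad\theta\in E^0(\cM),\ \eta\in E^0(\cZ).
$$
\end{enumerate}
\end{lemm}

\begin{proof}
By the splitting principle, $\ch$ sends the Thom class of a bundle $V$ to $\td(V)^{-1}$ times the ordinary Thom class of $V^\Lambda$. Apply this to an equivariant Pontryagin--Thom construction for $q$. We get $\ch(q_*\theta)=(Iq)_*(\ch(\theta)\td(T_q))$. The morphism $Iq$ is smooth, and it pulls $[I\cM]^{\vir}$ back to $[I\cM']^{\vir}$. This proves (1).

On $I\cA$, the section $\bar s$ takes values in $N^\Lambda$ and defines $[I\cZ]^{\vir}$. The same computation therefore shows that $\ch(f_*\eta)$ is Poincar\'e dual to
$$
(If)_*\big(\ch(\eta)\,\td(T_\cZ-T_\cB)\cap[I\cZ]^{\vir}\big).
$$
We have $I(\cM\times_\cB\cZ)=I\cM\times_{I\cB}I\cZ$, and its virtual class is the intersection product, over the smooth stack $I\cB$, of the two virtual classes. This proves (2).
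\end{proof}

Below, $\cP$ denotes a product of weighted projective stacks $\bP(w,\ldots,w)$, and $z=(z_1,\ldots,z_r)$ denotes the first Chern classes of the bundles $\cO(1)$ on its factors.

\begin{lemm}
\label{lemm:flag}
Let $\cZ$ be a stack over $k$, with finitely many vector bundles. There exist a flag bundle $q\colon\cZ'\to\cZ$, a representable $k$-morphism $\phi\colon\cZ'\to\cP$, and a series $u\in\bL[[z]]$ such that $q_*\phi^*u=1$, and such that on $\cZ'$ the given bundles are filtered by line bundles pulled back from $\cP$.
\end{lemm}

\begin{proof}
We may assume that $\cZ$ is connected. Add a bundle on which all stabilizers act faithfully, and let $\cZ'$ parametrize complete flags in all the bundles. Some monomial in the Chern roots restricts to the class of a point on the fibers. Its push-forward is a universal power series in Chern classes with constant term $1$, and we divide by this series to obtain $u$.

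Using an ample bundle on the coarse space, write each tautological line bundle as a ratio of two line bundles that have a globally generated power. Sections of these powers define $\phi$. It is representable because stabilizers act faithfully on the sum of the tautological line bundles.
\end{proof}

\begin{lemm}
\label{lemm:expand}
Let $X$ be smooth and projective, $B\subset X$ closed, and $f\colon\cZ\to X\times\cP$ a representable morphism with image in $B\times\cP$, all over $k$. Let $\eta$ be a power series over $\bL$ in Chern classes of vector bundles defined over $k$. Then
$$
f_*\eta=\sum_\alpha\tau_\alpha z^\alpha,\qquad\tau_\alpha\in\mathrm{Alg}(B).
$$
\end{lemm}

\begin{proof}
We first reduce to smooth $\cZ$. Let $\rho\colon\tilde\cA\to\cA\times\bA^1_t$ be a log resolution of the ideal $(J,t)$, and let $\Delta=\sum n_i\Delta_i$ be the resulting divisor. Near $\rho^{-1}(\cZ\times\bA^1)$, the pair $(\bar s,t)$ embeds $\cO(\Delta)$ as a subbundle of $N\oplus\cO$. Let $Q$ be the quotient; it is algebraic on each $\Delta_i$.

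The section $(0,1)$ of $Q$ vanishes exactly where $s$, divided by the equation of $\Delta$, vanishes. Over $t=1$ it is the section $-\bar s$ of $N$. Near its zeros, the divisor $\{t=0\}$ equals $\Delta$. Moving $t$ from $1$ to $0$, we find that the class defined by $\bar s$ is the push-forward of $e(Q)\,c_1(\cO(\Delta))$, with supports in $\Delta$. By the formal group law, $c_1(\cO(\Delta))$ is a sum of the classes $[\Delta_i]$ multiplied by power series in the $c_1(\cO(\Delta_j))$. So we may replace $\cZ$ by the smooth stacks $\Delta_i$.

Write $\cP=[U/T]$, with $U$ open in a representation $\bA$ of $T=\bG_m^r$. Then $\cZ=[Z/T]$, where $Z$ is a smooth variety, projective over $B\times U$. Extend it to a smooth $T$-variety $\bar Z$, projective over $B\times\bA$. After further blowups over the boundary, the bundles extend too. Thus $f_*\eta$ is the restriction of a class in
$$
\MU_T^*(X\times\bA)=\MU^*(X)[[z]].
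$$
Approximate $BT$ by $(\bP^M)^r$. The corresponding truncation of our class comes from the algebraic cobordism of a vector bundle over $B\times(\bP^M)^r$. By homotopy invariance and the projective bundle formula \cite{LM}, this group is $\bigoplus_\alpha\Omega_*(B)z^\alpha$.
\end{proof}

\subsection*{Integrality and parity}

\begin{prop}
\label{prop:parity}
\
\begin{enumerate}
\item All the integrals \eqref{eqn:int} lie in $R$.
\item Let $\cZ$ be a real stack with a real morphism to a projective space $\bP$. Assume that its image lies in a real closed subset $N$ with $N(\bR)=\emptyset$ and $\dim N<2^h-1$. If $\theta$ is a polynomial in Chern classes of algebraic vector bundles defined over $\bR$, then $\int_\cZ\theta\in\fm$.
\end{enumerate}
\end{prop}

\begin{proof}
Lemmas~\ref{lemm:rr} and~\ref{lemm:flag} give $\int_\cZ\theta=\int_\cP\phi_*(u\theta)$. By the Gysin sequence, $E^0(\cP)$ is the tensor product of the rings $R[[z]]/([w](z)^{d+1})$, one for each factor $\bP(w,\ldots,w)$ of dimension $d$. The integral is multiplicative. For one factor, the components of the inertia stack correspond to the zeros $t$ of $[w](z)$. The substitution $z=t+_F\exp_F(x)$ turns \eqref{eqn:int} into
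$$
\int g(z)=\sum_t\mathrm{Res}_{z=t}\frac{g(z)\log_F'(z)\,dz}{[w](z)^{d+1}}.
$$
Here $\log_F'(z)\in R[[z]]$. By Weierstrass preparation, the denominator is a unit times a monic polynomial over $R$. The sum is a coefficient of a remainder modulo this polynomial, so it lies in $R$. This proves (1).

For (2), apply Lemma~\ref{lemm:expand} to $\cZ'\to\bP\times\cP$ and project to $\cP$. The resulting series in $z$ has coefficients in the image of $\Omega_*(N)\to\bL$. By the generalized degree formula \cite[Theorem 4.4.7]{LM}, the $\bL$-module $\Omega_*(N)$ is generated by resolutions of closed subvarieties of $N$. Closed points have class $2$, and the other subvarieties have positive dimension below $2^h-1$. By {\bf (E1)}, the series lies in $\fm R[[z]]$.
\end{proof}

\subsection*{Localization}
Let $\bG_m$ act on $\cM$ and on a smooth stack containing it. We replace $\bG_m$ by a finite cover, so that it acts trivially on the fixed locus. Split the fixed locus into open and closed pieces $\cF$. On each, write the virtual normal bundle as $N_0-N_1$, where $N_0$ and $N_1$ have nonzero weights and weight components of constant rank.

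\begin{lemm}
\label{lemm:loc}
Let $L$ be an equivariant line bundle with $\int_\cM c_1(L)=1$. Then there is a piece $\cF$ on which $L$ is not equivariantly trivial, and a monomial $\Theta$ in the Chern classes of $L$ and of the weight components of $N_0$ and $N_1$, such that $\int_\cF\Theta\notin\fm$.
\end{lemm}

\begin{proof}
Write $E^0(B\bG_m)=R[[\lambda]]$. The equivariant version of \eqref{eqn:int}, applied to $c_1(L)$, is a series $\Phi\in1+\lambda K[[\lambda]]$. Apply Proposition~\ref{prop:parity}(1) to the bundles with fiber $\cM$ over $\bP^j\subset B\bG_m$. We find $\int_{\bP^j}\Phi\in R$ for all $j$, so $\Phi\in R[[\lambda]]$ by induction on the coefficients.

For a given $\cF$, let $A\subset E^0(\cF)$ be the $R$-span of the monomials $\Theta$. It is a finite $R$-algebra. The equivariant Euler class $e(N_0)$ lies in $A[[\lambda]]$. Modulo $\fm$ and nilpotents it is a product of series $[w](\lambda)$ with $w\ne0$, by {\bf (E2)}, and these are nonzero by {\bf (E1)}. By Nakayama's lemma, $A[[\lambda]]/(e(N_0))$ vanishes at the prime $\fm R[[\lambda]]$. Hence
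$$
\delta=\kappa_\cF\,e(N_0),\qquad\text{for some }\ \delta\in R[[\lambda]]\setminus\fm R[[\lambda]],\quad\kappa_\cF\in A[[\lambda]].
$$
We may use the same $\delta$ for all $\cF$.

Now apply the virtual localization formula \cite{GP} to $I\cM$. Its fixed locus is the union of the $I\cF$, with virtual normal bundles $N_0^\Lambda-N_1^\Lambda$. For any bundle $V$, the class $\ch(e(V))$ is $\td(V)^{-1}$ times the ordinary Euler class of $V^\Lambda$. The formula therefore reads
$$
\delta\,\Phi=\sum_\cF\int_\cF\kappa_\cF\,e(N_1)\,c_1(L),
$$
with equivariant classes on the right. The left side is nonzero modulo $\fm$, hence so is one of the summands.
\end{proof}

\subsection*{Symmetric powers}
For a smooth stack $\cB$, we use the external power operations
$$
P_m\colon\MU^{2j}(\cB)\to\MU^{2jm}([\cB^m/\fS_m])
$$
of \cite{Qui}, \cite{BMMS}. They are natural and multiplicative. They send the Thom class of $V$ to that of $V\boxplus\cdots\boxplus V$, and they satisfy
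\begin{equation}
\label{eqn:sum}
P_m(\tau+\sigma)=\sum_{i+j=m}\mathrm{tr}_{\fS_i\times\fS_j}^{\fS_m}\big(P_i(\tau)\times P_j(\sigma)\big).
\end{equation}
Our push-forwards are built from Thom classes. So, making product choices in the definition of $(f^m)_*$, we have
\begin{equation}
\label{eqn:power}
P_m(f_*\eta)=(f^m)_*P_m(\eta).
\end{equation}
The same holds for flag bundles.

\section{Real deformations}
\label{sect:oval}

Here we prove Theorem~\ref{theo:oval}. Suppose that $X$ is ruled. Choose smooth projective varieties $V$ and $\tilde X$ over $k$, with birational morphisms
$$
X\leftarrow\tilde X\to V\times\bP^1.
$$
Then $\tilde X$ is the blowup of a subscheme $Z\subsetneq X$. Let $D_1$ and $D_2$ be the pull-backs to $\tilde X$ of an ample divisor on $V$ and of a $k$-point of $\bP^1$. Choose a divisor $B\in|\cO_X(b)|$, with $b>0$, that contains $Z$ and the images of $D_1$ and $D_2$.

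\subsection*{Degeneration}
Let $\bG_m$ act on the second factor of $X\times\bP^1$, and blow up $B\times0$. The strict transform of $X\times0$ is a copy of $X$. It has an open neighborhood $\cW^\circ$ isomorphic to the total space of $\cO_X(-B)$. The projection $\cW^\circ\to\bA^1$ is given by pairing with the equation of $B$. In particular, $\cW^\circ$ is disjoint from $B\times(\bP^1\setminus0)$.

Next blow up the closure of $Z\times(\bP^1\setminus0)$, and resolve singularities equivariantly. Neither step changes $\cW^\circ$. We obtain a smooth projective $\bG_m$-variety $\cW\to\bP^1$ over $k$ such that:
\begin{itemize}
\item over $\bP^1\setminus0$, it is $\tilde X\times(\bP^1\setminus0)$;
\item $X$ is a component of the fixed locus, with normal bundle $\cO_X(-b)$;
\item the closures $\cD_i$ of $D_i\times(\bP^1\setminus0)$ are disjoint from $X$;
\item some ample line bundle $\cO_\cW(1)$ restricts to a power of $\cO_X(1)$.
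\end{itemize}

Let $x\in X(\bC)$ be a general point, and let $C\simeq\bP^1$ be the fiber of $\tilde X\to V$ through $x$. For $t\in\bP^1$, let $\cM_t$ be the stack of genus zero stable maps $f$ to $\cW$ with two marked points $p,p'$, such that $f(p)=(x,t)$. We require that the degrees on $\cO_{\bP^1}(1)$, $\cD_1$, $\cD_2$ and $\cO_\cW(1)$ are those of $C\times\infty$. The first three degrees are $0,0,1$. Let $L$ be the pull-back of $\cO(\cD_2)$ by evaluation at $p'$.

Every map in $\cM_\infty$ has degree one onto $C\times\infty$, whose normal bundle is trivial. So $\cM_\infty\simeq C$ is unobstructed, and $L$ has degree one. By deformation invariance,
\begin{equation}
\label{eqn:one}
\int_{\cM_0}c_1(L)=1,
\end{equation}
for every height $h$.

\subsection*{Fixed loci}
Consider a fixed point $f$ of $\cM_0$. Let $C_0$ be the connected component of $f^{-1}(X)$ containing $p$. Where $p'\in C_0$, the bundle $L$ is equivariantly trivial. So assume that $p'\notin C_0$.

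The rest of the curve consists of {\em tails}, each attached to $C_0$ at one node. At that node the tail covers a fiber of $\cW^\circ\to X$. This fiber lies over a point of $B$, because $f$ has degree zero over $\bP^1$. There is at least one tail, and $x\notin B$. So $C_0$ has degree $e>0$ on $\cO_X(1)$.

Tails are parametrized by open and closed substacks of the fixed loci in the spaces of stable maps to $\cW$ with one or two marked points. These substacks do not depend on $x$ and are defined over $k$. We decompose them into connected components $\cT_a$ over $k$. Evaluation at the node gives morphisms $\cT_a\to X$ with image in $B$.

The smoothing parameters of the attaching nodes have nonzero weight. As in \cite{GP}, it follows that this part of the fixed locus, with its obstruction theory, is a finite disjoint union of stacks
\begin{equation}
\label{eqn:fixed}
\cF=\Big[\Big(\overline M(X,x)\times_{\prod X^{m_a}}\prod_a\cT_a^{m_a}\Big)\Big/\prod_a\fS_{m_a}\Big].
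\end{equation}
Here $\overline M(X,x)$ is the stack of all genus zero stable maps $C_0\to X$ of degree $e$, with a marked point $p\mapsto x$ and marked points $n_{a,i}$ for $1\le i\le m_a$. The tail carrying $p'$ has index $a=0$, and $m_0=1$. All maps of degree $e$ occur, because the four line bundles defining $\cM_0$ restrict to powers of $\cO_X(1)$.

By the normalization sequence, the virtual normal bundle of $\cF$ is
$$
\sum_{a,i}\Big(N_{\cT_a}+T_{n_{a,i}}C_0\otimes T_{n_{a,i}}C_{a,i}-\cO(-b)|_{f(n_{a,i})}\Big)-\rH^1\big(C_0,f^*\cO(-b)(-p)\big).
$$
Here $C_{a,i}$ is the tail at $n_{a,i}$, and $N_{\cT_a}$ is the virtual normal bundle of $\cT_a$, pulled back from the corresponding factor. We write $N_{\cT_a}$ as a difference of bundles defined over $k$.

\subsection*{Choice of the height}
Let $e_0$ be the largest degree $e$ occurring in \eqref{eqn:fixed}. Pick a point $y$ in a component of $Y(\bR)$ that misses $D$. Let $N$ be the coarse space of genus zero stable maps $f\colon(\Gamma,p,p')\to Y$ of degree at most $e_0$, with $f(p)=y$ and $f(p')\in D$. It is a real projective scheme.

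\begin{lemm}
\label{lemm:empty}
The scheme $N$ has no real points.
\end{lemm}

\begin{proof}
A real point gives an antiholomorphic automorphism $\sigma$ of $\Gamma$ that fixes $p$ and $p'$ and satisfies $f\circ\sigma=\bar f$. It has finite order, by stability. Since $\Gamma$ is a tree, $\sigma$ preserves each component in the chain from $p$ to $p'$. It fixes the two points where the chain enters and leaves that component. Placing them at $0$ and $\infty$, we have $\sigma(t)=c\bar t$ with $|c|=1$. So $\sigma$ fixes a circle through both points. The images of these circles connect $y$ to $D(\bR)$ inside $Y(\bR)$, which is impossible.
\end{proof}

We now fix $h$ with $2^h-1>\dim N$.

\subsection*{Moving the count to $Y$}
By \eqref{eqn:one} and Lemma~\ref{lemm:loc}, we have $\int_\cF\Theta\notin\fm$ for some $\cF$ as in \eqref{eqn:fixed} and some monomial $\Theta$. Apply Lemma~\ref{lemm:flag} to each $\cT_a$ and to the bundles on it that enter $\Theta$. We obtain morphisms $f_a\colon\cT_a'\to X\times\cP_a$ and series $u_a$. By Lemma~\ref{lemm:expand},
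\begin{equation}
\label{eqn:tau}
\tau_a:=(f_a)_*u_a=\sum_\alpha\tau_{a,\alpha}z^\alpha,\qquad\tau_{a,\alpha}\in\mathrm{Alg}(B).
\end{equation}
Put
$$
\cN(X,x)=\Big[\Big(\overline M(X,x)\times\prod_a\cP_a^{m_a}\Big)\Big/\prod_a\fS_{m_a}\Big]\longrightarrow\prod_a\big[(X\times\cP_a)^{m_a}/\fS_{m_a}\big].
$$
Let $\cF'\to\cF$ be obtained by replacing each $\cT_a$ with $\cT_a'$. On $\cF'$, the class $\Theta$ is a polynomial in the Chern classes of the following bundles, pulled back from $\cN(X,x)$:
\begin{equation}
\label{eqn:bundles}
\rH^1\big(C_0,f^*\cO(-b)(-p)\big),\qquad\bigoplus_iG_i,\qquad\bigoplus_iT_{n_{a,i}}C_0\otimes G_i.
\end{equation}
Here $G$ runs over line bundles on the $\cP_a$, and $G_i$ is its pull-back from the $i$-th factor. We keep the name $\Theta$ for this polynomial. The two parts of Lemma~\ref{lemm:rr}, together with \eqref{eqn:power}, give
$$
\int_\cF\Theta=\int_{\cF'}\Theta\prod_aP_{m_a}(u_a)=\int_{\cN(X,x)}\Theta\prod_aP_{m_a}(\tau_a).
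$$

The last expression involves only a polarized variety, a point on it, and some classes in complex cobordism. It makes sense on every fiber of our family, and it is constant along the chosen path. Hence
\begin{equation}
\label{eqn:odd}
\int_{\cN(Y,y)}\Theta\prod_aP_{m_a}(\tau_a)\notin\fm.
\end{equation}

For $j\ge1$, the classes $P_j(2)$ and $P_j(z_i)$ are nilpotent modulo $\fm$, by {\bf (E2)}. By \eqref{eqn:sum} and multiplicativity, $P_{m_a}(\tau_a)$ does not change modulo $\fm$ if we add to $\tau_a$ a multiple of $2^M$ or of $z_i^M$, for $M$ large. By Proposition~\ref{prop:parity}(1), such changes preserve \eqref{eqn:odd}.

So we may truncate the series \eqref{eqn:tau}. By assumption, its coefficients have odd multiples in $\mathrm{Alg}(D)$. Modulo $2^M$, both odd denominators and signs can be replaced by positive integers. We may therefore assume that each $\tau_a$ is a finite sum of classes $[Z'\to D]\,z^\alpha$, with $Z'$ smooth and projective over $\bR$. That is, $\tau_a$ is the push-forward of the Euler class of a vector bundle on $Z_a\times\cP_a$, for a smooth projective scheme $Z_a\to D$, with everything defined over $\bR$.

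By \eqref{eqn:sum}, \eqref{eqn:power} and Lemma~\ref{lemm:rr}(2), the integral \eqref{eqn:odd} is now an integral over the real stack
$$
\Big[\Big(\overline M(Y,y)\times_{\prod Y^{m_a}}\prod_a(Z_a\times\cP_a)^{m_a}\Big)\Big/\prod_a\fS_{m_a}\Big].
$$
The bundles \eqref{eqn:bundles} are defined over $\bR$, so the integrand is a polynomial in Chern classes of bundles defined over $\bR$. Forgetting all marked points except $p$ and $n_{0,1}$ maps this stack to $N$. By Lemma~\ref{lemm:empty} and Proposition~\ref{prop:parity}(2), the integral lies in $\fm$. This contradicts \eqref{eqn:odd} and proves Theorem~\ref{theo:oval}. \qed

\section{Singular points}
\label{sect:cubics}

Let $X\subset\bP^{n+1}$ be a cubic with singularities of type $\sA$, where $n\ge3$. A point of type $\sA_s$ has local equation
$$
w_1^2+\cdots+w_n^2+v^{s+1}=0.
$$
Equivalently, the singular scheme at this point is $\mathrm{Spec}\,\bC[v]/(v^s)$.

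\subsection*{Vanishing cycles}
Let $X_t$ be a smooth complex cubic close to $X$. Up to homotopy, $X$ is obtained from $X_t$ by attaching $(n+1)$-cells along the vanishing cycles, of which there are $s$ for each $\sA_s$-point; see \cite{Dim} for this and the other standard facts used below. Consider the condition
\begin{itemize}
\item[{\bf (V)}] the vanishing cycles are linearly independent in $\rH_n(X_t,\bF_2)$.
\end{itemize}

\begin{lemm}
\label{lemm:V}
If $\Sigma$ is linearly independent of length at most $n+1$, then {\bf (V)} holds.
\end{lemm}

\begin{proof}
Suppose that there is a relation. Vanishing cycles of different points are orthogonal. So the part of the relation that comes from an $\sA_s$-point lies in the radical of its Milnor lattice modulo $2$. It is therefore either zero or, for odd $s$, the sum $\delta_1+\delta_3+\cdots+\delta_s$ of disjoint vanishing cycles.

Since $\Sigma$ imposes independent conditions on cubic forms, nearby cubics unfold the singularities versally. Hence some nearby cubic has only nodes, whose vanishing cycles are exactly those occurring in the relation. These nodes are linearly independent, as this is an open condition. Let $r$ be their number, so $1\le r\le n+1$. Cubics with $r$ linearly independent nodes form an irreducible family. Thus on all of them the sum of the $r$ vanishing cycles is zero modulo $2$.

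A general cubic $\sum_{i<j<l}c_{ijl}x_ix_jx_l=0$ has nodes at the $n+2$ coordinate points and is smooth elsewhere. Smoothing some of the nodes, we see that any $r$ of its vanishing cycles sum to zero modulo $2$. As $r<n+2$, they are all congruent. So we may take $r=2$.

Now consider the cubic
$$
x_0(x_4^2+\cdots+x_{n+1}^2)+x_1^3+\cdots+x_{n+1}^3=0.
$$
It has a single singular point, of type $\tilde{\mathsf E}_6$. Its Tjurina algebra is spanned by monomials of degree at most $3$, so nearby cubics unfold it versally. Among them is one with singularities $\sA_1+\sA_2$, which deforms to a cubic with two nodes. The second vanishing cycle of the $\sA_2$-point meets the vanishing cycle of one node once and misses that of the other. So these two cycles are not congruent, a contradiction.
\end{proof}

\subsection*{Algebraic classes}
Assume that $n$ is odd. An $\sA_s$-point is resolved by blowing up $\lceil s/2\rceil$ infinitely near points, which are determined by $\Sigma$. Let $\pi\colon\tilde X\to X$ be this resolution; it is defined over $k$.

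Over each point $o$ that is blown up, the exceptional divisor is a quadric $Q_o$ of dimension $n-1$. It is smooth if $o$ is a node. Otherwise it is a cone over a smooth quadric of odd dimension, and the next point to be blown up, if there is one, is its vertex. So the exceptional locus of $\pi$ is paved by affine spaces.

For $1\le j\le n-1$, define $\gamma_{o,j}\in\MU_{2j}(\tilde X)$ as follows.
\begin{itemize}
\item If $Q_o$ is smooth, take a $j$-dimensional linear subspace of $Q_o$ if there is one, and a smooth linear section of dimension $j$ otherwise.
\item If $Q_o$ is a cone, take the cone over such a subvariety of dimension $j-1$ of its base, blown up at the vertex.
\end{itemize}
These subvarieties move in connected families, with one exception: a smooth $Q_o$ has two rulings of dimension $(n-1)/2$. Their classes, including both rulings, generate the homology of the exceptional locus in positive degrees. Together with points, they therefore generate its complex cobordism. We write $H^i$ for the class of a general linear section of codimension $i$, and we localize all groups at $2$.

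\begin{lemm}
\label{lemm:classes}
Assume {\bf (V)}. Then the two rulings of a smooth $Q_o$ have the same class in $\MU_*(\tilde X)$. For every closed $B\subsetneq\tilde X$ over $k$, every $\tau\in\mathrm{Alg}(B)$ has the form
\begin{equation}
\label{eqn:classes}
\tau=\sum_{i\ge1}a_iH^i+\sum_{o,j}a_{o,j}\gamma_{o,j},\qquad a_i,\,a_{o,j}\in\bL_{(2)},
\end{equation}
where $a_{o,j}$ depends only on $j$ and on the Galois orbit of $o$.
\end{lemm}

\begin{proof}
By {\bf (V)}, we have $\rH_i(X)=\rH_i(X_t)$ for $i\ne n$, and $\rH_n(X)$ is free. Since the degree and the dimension of $X$ are odd, its even homology is generated by linear sections. The Atiyah--Hirzebruch spectral sequence degenerates. So $\MU_*(X)\to\rH_*(X)$ is onto, and $\MU_{2*}(X)$ is generated by the $H^i$, $i\ge0$.

Let $\gamma,\gamma'$ be the two rulings. Let $W\subset\tilde X$ be the preimage of a small conical neighborhood of the corresponding singular point, with link $\partial W$. The reflection $w_1\mapsto-w_1$ exchanges $\gamma$ and $\gamma'$. It acts trivially on $\rH^i(W)$ for $i\ge n+1$, hence on the torsion-free group
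$$
\MU^{n+1}(W)=\MU_{n-1}(W,\partial W).
$$
So $\gamma-\gamma'$ maps to zero in this group, and comes from the reduced cobordism of $\partial W$ in degree $n-1$. The latter equals $\rH_{n-1}(\partial W)$, because $\partial W$ is $(n-2)$-connected.

By {\bf (V)} and Poincar\'e duality, $\rH_n(X_t)$ surjects onto the sum of the duals of the Milnor lattices. These in turn surject onto the groups $\rH_{n-1}(\partial W)$. Hence
$$
\MU_n(X)\to\MU_n(X,X\setminus\Sigma)=\bigoplus\rH_{n-1}(\partial W)
$$
is onto. So these groups map to zero in $\MU_{n-1}(X\setminus\Sigma)$, and $\gamma=\gamma'$ on $\tilde X$.

The kernel of $\pi_*$ comes from the exceptional locus, and the class of a point is $H^n/3$. This gives \eqref{eqn:classes}. There is no term with $i=0$, since $\tau$ restricts to zero at a general point.

Let $\xi_o$ be the pull-back to $\tilde X$ of $c_1(\cO(-Q_o))$, and consider the pairings $\langle\tau,\xi_o^l\rangle\in\bL$ for $l\ge1$. They are determined by Chern numbers, so they are constant on Galois orbits. We have:
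\begin{itemize}
\item $\langle H^i,\xi_o^l\rangle=0$ for $i\ge1$;
\item $\langle\gamma_{o',j},\xi_o^l\rangle=0$, unless $o=o'$ or $o$ lies over $o'$;
\item $\langle\gamma_{o,j},\xi_o^l\rangle$ is $0$ for $l>j$, and is $1$ or $2$ for $l=j$.
\end{itemize}
So the pairings determine the $a_{o,j}$ through a triangular system with nonzero diagonal, which depends only on the type of the singular point. The last claim follows.
\end{proof}

\subsection*{Cubics with an oval}
Consider the real quadric without real points
$$
Q=\{x_0=x_1^2+\cdots+x_{n+1}^2=0\}\subset\bP^{n+1}.
$$

\begin{prop}
\label{prop:general}
Let $X$ be a cubic of odd dimension $n\ge3$ over $k\subset\bC$, with singularities of type $\sA$, satisfying {\bf (V)}. Assume that a complex projective transformation takes $\Sigma_\bC$ to a real subscheme $\Sigma'\subset Q$, in such a way that complex conjugation preserves the image of each Galois orbit. Then $X$ is not ruled over $k$.
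\end{prop}

\begin{proof}
Let $\cV$ be the vector space of cubic forms whose partial derivatives vanish on $\Sigma'$. Let $\cV^\circ\subset\cV$ be the Zariski open subset where the singular scheme equals $\Sigma'$. Both are defined over $\bR$, and $\cV^\circ$ contains a copy of $X_\bC$. All members of $\cV^\circ$ have the same singularity types, and the same sequence of blowups of $\bP^{n+1}$ resolves them. So their resolutions form a smooth family. We polarize it by a combination of the hyperplane class and the exceptional divisors, whose coefficients depend only on the step at which a divisor appears. This polarization is defined over $k$ on $\tilde X$, and over $\bR$ on the real members.

The space $\cV$ contains the form
$$
x_0(x_1^2+\cdots+x_{n+1}^2-x_0^2).
$$
Its real zero set is smooth, and is the disjoint union of a hyperplane and a sphere. Let $Y$ be the resolution of a nearby real member of $\cV^\circ$. It is a real deformation of $\tilde X$, and $Y(\bR)$ has a component close to the sphere.

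Let $D\subset Y$ be the union of the exceptional locus and a general real hyperplane section close to $\{x_0=0\}$. Then $D$ misses that component. Parallel transport preserves the classes $H^i$ and $\gamma_{o,j}$. The group $\mathrm{Alg}(D)$ is an $\bL$-module that contains $H^i$ for $i\ge1$. It also contains $\gamma_{o,j}+\gamma_{\bar o,j}$, which is the class of a complex variety viewed as a real scheme. No point $o$ is real, and $o$ and $\bar o$ come from the same Galois orbit. So every class \eqref{eqn:classes} has an odd multiple in $\mathrm{Alg}(D)$, and Theorem~\ref{theo:oval} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
A ruling would descend to a finitely generated subfield, over which $\Sigma$ still has no point of odd degree. So we may assume that $k\subset\bC$. All Galois orbits have even size. Thus the length of $\Sigma$ is even, hence at most $n+1$, and {\bf (V)} holds by Lemma~\ref{lemm:V}.

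Split each orbit into two equal halves. This writes $\Sigma_\bC$ as a disjoint union of two copies of a scheme $\Sigma_1$ of length at most $(n+1)/2$. Embed $\Sigma_1$ as a linearly independent subscheme of
$$
\Pi=\{x_0=0,\ x_1=ix_2,\ x_3=ix_4,\ \ldots,\ x_n=ix_{n+1}\}\simeq\bP^{(n-1)/2}.
$$
The space $\Pi$ lies in $Q$ and is disjoint from its conjugate. So $\Sigma'=\Sigma_1\sqcup\bar\Sigma_1\subset Q$ is real and linearly independent. Every isomorphism between linearly independent finite subschemes is induced by a projective transformation. Indeed, the two embeddings are given by two surjections from the space of linear forms onto the same algebra. Now apply Proposition~\ref{prop:general}.
\end{proof}

\subsection*{Even dimensions}

\begin{prop}
\label{prop:even}
Let $X$ be a cubic of even dimension $n\ge4$ over $k\subset\bC$, whose singularities are at most $n$ linearly independent nodes, none of odd degree. Assume that the class in $\rH_n(X,\bQ)$ of every $k$-subvariety of dimension $n/2$ is proportional to that of a linear section. Then $X$ is not ruled over $k$.
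\end{prop}

\begin{proof}
By Lemma~\ref{lemm:V}, the homology of $X$ is free after localization at $2$. The $H^i$ with $i\ge1$ have odd degree, so they span a direct summand of the free module $\MU_*(X)$. For $\tau\in\mathrm{Alg}(B)$, the Chern--Dold character of $\pi_*\tau$ is a combination of classes of $k$-cycles of dimension below $n$. By assumption, $\pi_*\tau$ lies in that summand. The quadrics $Q_o$ now have odd dimension, so there is no second ruling. We obtain \eqref{eqn:classes} as before, and the rest of the proof is unchanged, with
$$
\Pi=\{x_0=x_{n+1}=0,\ x_1=ix_2,\ \ldots,\ x_{n-1}=ix_n\}.
$$
\end{proof}

\subsection*{Examples}
A general cubic singular at a given set of linearly independent points has nodes there and is smooth elsewhere. This follows by smoothing some nodes of the $(n+2)$-nodal cubic in the proof of Lemma~\ref{lemm:V}.

\begin{exam}
\label{exam:real}
Let $n\ge3$ be odd. Take a general real cubic $X$ that is singular at $[0:1:\pm i:0:\cdots:0]$ and close to
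$$
x_0(x_0^2+x_1^2+\cdots+x_{n+1}^2)=0.
$$
Then $X_\bC$ is rational, and $X(\bR)$ is diffeomorphic to $\bP^n(\bR)$. By Theorem~\ref{theo:main}, $X$ is not rational over $\bR$.
\end{exam}

\begin{exam}
\label{exam:hasse}
Let $n\ge5$ be odd. Embed
$$
\Sigma=\mathrm{Spec}\big(\bQ(\sqrt{13})\times\bQ(\sqrt{17})\times\bQ(\sqrt{221})\big)
$$
in $\bP^{n+1}_\bQ$ as a linearly independent subscheme, and let $X$ be a general cubic over $\bQ$ singular along $\Sigma$. In every completion of $\bQ$, one of $13$, $17$, $221$ is a square. So over every completion, $X$ has a rational node and is rational. By Theorem~\ref{theo:main}, it is not rational over $\bQ$.
\end{exam}

\end{document}
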